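\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Optimal regularization of convex functions]{Regularization of convex functions on manifolds of nonpositive curvature: the class $C^{1,1}$ is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a complete Riemannian manifold of nonpositive sectional curvature, inf convolutions with squared distances yield convex approximations of class $C^{1,1}$. We prove that no method can do better. For every $n\geq 4$ we construct a complete $n$-manifold with $-1\leq K\leq 0$ and positive injectivity radius which has a convex exhaustion function, but on which every convex function of class $C^2$ is constant. In dimension three we construct such a manifold with a convex exhaustion function but with none of class $C^2$. Thus the smoothing problem of Greene and Wu has a negative answer in nonpositive curvature, even for approximation on compact sets.

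We also show that uniform approximation by $C^2$ convex functions fails on a Cartan--Hadamard manifold of bounded curvature and on the Hilbert space. This answers questions of Azagra and of Azagra and Mudarra.
\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent A real function $f$ on a Riemannian manifold $M$ is called \emph{convex} if $f\circ\gamma$ is convex for every geodesic segment $\gamma$, and an \emph{exhaustion} if its sublevel sets are compact. We write $K$ for the sectional curvature of $M$, and
$$
f_\lambda(x)=\inf_{y\in M}\Big\{f(y)+\frac{1}{2\lambda}d(x,y)^2\Big\}
$$
for the inf convolution of $f$. By combining inf and sup convolutions, Lasry and Lions \cite{LL} obtained $C^{1,1}$ approximations of bounded uniformly continuous functions on Hilbert spaces. Azagra and Ferrera \cite{AF15} extended their theorem to manifolds of bounded curvature with positive injectivity and convexity radii.

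One reason to study such formulas on manifolds is that mollifiers do not preserve convexity there. Greene and Wu \cite{GW76,GW79} proved that \emph{strongly} convex functions can be approximated by $C^\infty$ convex functions, and left open the case of functions which are merely convex. Smith \cite{Smith} found noncompact flat surfaces on which global approximation fails. For uniform approximation this cannot happen on a complete flat surface, by the results of \cite{A}.

When $M$ is complete and $K\leq 0$, Azagra and Ferrera \cite{AF06} showed that inf convolutions preserve convexity, and so obtained convex approximations of class $C^1$ on bounded sets. Azagra \cite{A} made the approximation uniform on Cartan--Hadamard manifolds, and wrote that he expected $C^\infty$ approximation to be possible. The corresponding question for the Hilbert space is asked in \cite{A}, and again by Azagra and Mudarra in \cite[Open Problem 1.4]{AM}.

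In all these results the low degree of smoothness looks like a defect of the method. Our main theorem says that it is not.

\begin{theorem}\label{main}
For every $n\geq 4$ there is a complete Riemannian manifold $M$ of dimension $n$, with $-1\leq K\leq 0$ and positive injectivity radius, such that:
\begin{enumerate}
\item $M$ has a Lipschitz convex exhaustion function $f$, and it has convex exhaustion functions with Lipschitz gradient;
\item every convex function of class $C^2$ on $M$ is constant;
\item on the universal cover of $M$, which is a Cartan--Hadamard manifold, no convex function of class $C^2$ lies at bounded distance from the lift of $f$.
\end{enumerate}
\end{theorem}

These manifolds satisfy all the hypotheses of the regularization theorem of \cite{AF15}. The failure in (2) is not caused by their behavior at infinity: it can be detected on a compact set, see Remark \ref{local}. Smoothing on compact sets already fails in dimension three.

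\begin{theorem}\label{three}
There is a complete three-dimensional Riemannian manifold, with $-1\leq K\leq 0$ and positive injectivity radius, which has a convex exhaustion function but has none of class $C^2$. It has a convex exhaustion function which is not a pointwise limit of $C^2$ convex functions.
\end{theorem}

A set is \emph{totally convex} if it contains every geodesic segment whose endpoints belong to it. Sublevel sets of convex functions have this property.

\begin{corollary}\label{sets}
The manifolds of Theorems \ref{main} and \ref{three} are exhausted by compact totally convex domains, but contain no compact totally convex domain with boundary of class $C^2$.
\end{corollary}

In infinite dimensions no curvature is needed. For $x\in\ell_2$ let $x^+$ be the vector with coordinates $\max\{x_i,0\}$. The function $\|x^+\|$ is the distance to the negative cone, so it is convex and $1$-Lipschitz.

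\begin{theorem}\label{hilbert}
No convex function $g\in C^2(\ell_2)$ satisfies $\sup_{x\in\ell_2}\big|g(x)-\|x^+\|\big|<\infty$.
\end{theorem}

By contrast, smooth convex approximation on bounded subsets of $\ell_2$ is possible, by the work of Deville, Fonf and H\'ajek \cite{DFH}; see the discussion in \cite{AM}.

The next statement shows that our results are sharp, both in the degree of smoothness and in the curvature. It is obtained with known methods: (1) combines \cite{AF06,AF15} with the gluing procedure of \cite{A,AM}, and (2) is close to the smoothing of convex sets in negative curvature by Parkkonen and Paulin \cite{PP}.

\begin{proposition}\label{positive}
Let $f$ be a convex function on a complete finite-dimensional Riemannian manifold $M$.
\begin{enumerate}
\item If $K\leq 0$, then $f$ is a uniform limit of convex functions with locally Lipschitz gradients.
\item If $K<0$, then $f$ is a limit of $C^\infty$ convex functions, uniformly on compact sets.
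\end{enumerate}
\end{proposition}

Let us describe the idea behind Theorem \ref{main}. We take $M=\Sigma\times\R^2$, where $\Sigma$ is a closed surface into which five flat cylinders have been inserted, as in Thurston's grafting. We then let the heights of the cylinders be convex functions $w_1,\dots,w_5$ on $\R^2$. This variant of the warped products of Bishop and O'Neill \cite{BO} has $K\leq 0$. Geodesics crossing the $i$-th cylinder are deflected in the direction of $\nabla w_i$. As a result, a convex function on $M$ induces a convex function $u$ on $\R^2$ which satisfies approximately $\langle\nabla u,\nabla w_i\rangle\geq 0$. We choose the $w_i$ so that the level curves of $u$ must be straight on one side of a line, and must bend at a definite rate on the other side. The distance to a square behaves in this way, but a nonconstant $C^2$ function cannot.

The paper is arranged as follows. Proposition \ref{positive} is proved in Section 2. Section 3 contains the lemma in the plane which detects the jump of the second derivative. The manifold of Theorem \ref{main} is built in Section 4, and its convex functions are studied in Section 5. Sections 6 and 7 deal with dimension three and with the Hilbert space. We do not know whether there are real-analytic metrics as in Theorem \ref{main}, nor whether statements (2) and (3) of that theorem can hold in dimension three under the same hypotheses.

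Manifolds are connected and metrics are of class $C^\infty$. For standard facts of Riemannian geometry we refer to \cite{Sakai}. Lipschitz gradients are understood in the sense of \cite{AF15}, that is, by means of parallel translation. We will often use Schwarz's criterion: a continuous function $h$ on an interval is convex if
$$
\limsup_{s\to 0}s^{-2}\big(h(t+s)+h(t-s)-2h(t)\big)\geq 0\quad\text{for every interior point } t.
$$

\section{General properties of inf convolutions of convex functions}

In this section $M$ is complete and finite dimensional, with $K\leq 0$. On the universal cover $\widetilde M$ the distance is a convex function of both variables, and the infimum over one variable of a jointly convex function is convex \cite[Lemma 3.1]{AF06}. Let $f$ be convex on $M$ and let $\Theta$ be convex and nondecreasing. The function $\inf_y\{f(y)+\Theta(d(\cdot,y))\}$ lifts to the function given by the same formula on $\widetilde M$. Hence it is convex whenever it is finite.

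\begin{lemma}\label{moreau}
Let $f$ be convex and $L$-Lipschitz, $L>0$. Then $f_\lambda$ is convex, $f-\lambda L^2/2\leq f_\lambda\leq f$, and $\nabla f_\lambda$ is locally Lipschitz. If $K$ is bounded, then $\nabla f_\lambda$ is Lipschitz.
\end{lemma}
\begin{proof}
Only the statements on the gradient need a proof, and we may work in $\widetilde M$. The infimum defining $f_\lambda(x)$ is attained at a point $y$ with $d(x,y)\leq 2\lambda L$, and the smooth function $f(y)+d(\cdot,y)^2/2\lambda$ touches $f_\lambda$ from above at $x$. If $K\geq -k^2$ on the ball $B(x,2\lambda L)$, where $k>0$, the Hessian of this function at $x$ is at most $\Lambda=2Lk\coth(2\lambda Lk)$. By Schwarz's criterion, $f_\lambda-\frac{\Lambda}{2}d(\cdot,y_0)^2$ is concave, for every $y_0$, on any region where this bound holds. A function which is locally $C$-semiconvex and locally $C$-semiconcave has a $12C$-Lipschitz gradient \cite[Proposition 5.2]{AF15}, and the lemma follows.
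\end{proof}

We will use the smooth maxima of \cite{A}. Given $\delta>0$, take a smooth, even, convex function $\vartheta$ with $\vartheta(s)=|s|$ for $|s|\geq\delta$, and put
$$
\mu_\delta(a,b)=\tfrac12\big(a+b+\vartheta(a-b)\big).
$$
This function is convex and nondecreasing in each variable. It lies between $\max\{a,b\}$ and $\max\{a,b\}+\delta/2$, and equals $\max\{a,b\}$ when $|a-b|\geq\delta$.

\begin{proof}[Proof of Proposition \ref{positive}]
(1) Let $E_n$ be the open set of points near which $f$ is $n$-Lipschitz. These sets increase to $M$, and after multiplying $f$ by a small constant we may assume $E_1\neq\emptyset$. For $x\in E_n$ convexity gives $f(y)\geq f(x)-n\,d(x,y)$ for all $y$. Thus $f^{[n]}=\inf_y\{f(y)+n\,d(\cdot,y)\}$ is convex and $n$-Lipschitz, $f^{[n]}\leq f$, and $f^{[n]}=f$ on $E_n$.

Given $\varepsilon>0$, set $\varepsilon_n=\varepsilon(1-2^{-n})$ and $\delta_n=\varepsilon 2^{-n-2}$. Lemma \ref{moreau} provides convex functions $h_n$ with locally Lipschitz gradients such that
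$$
f^{[n]}-\varepsilon_n-\delta_n\leq h_n\leq f^{[n]}-\varepsilon_n .
$$
Define $g_1=h_1$ and $g_m=\mu_{\delta_m}(g_{m-1},h_m)$. If $m>n$, then on $E_n$ we have $g_{m-1}\geq h_n\geq h_m+\delta_m$, so $g_m=g_{m-1}$ there. Hence $g=\lim g_m$ is convex and has a locally Lipschitz gradient, and $f-\varepsilon\leq g\leq f$.

(2) By what we have just seen, it is enough to approximate $u=f_\lambda$, where $f$ is Lipschitz and nonconstant. On $U=\{u>\inf u\}$ we have $\nabla u\neq0$. Working in $\widetilde M$, the infimum defining $u(x)$ is attained at $y(x)=\exp_x(-\lambda\nabla u(x))$.

Let $\gamma$ be a unit speed geodesic with $\gamma(0)=x\in U$ and $\gamma'(0)=v$. For small $h$, let $\zeta:[-h,h]\to\widetilde M$ be the geodesic with $\zeta(\pm h)=y(\gamma(\pm h))$, and put $D(s)=d(\gamma(s),\zeta(s))^2$. Since $f\circ\zeta$ is convex,
$$
u(\gamma(h))+u(\gamma(-h))-2u(x)\geq\frac{1}{2\lambda}\big(D(h)+D(-h)-2D(0)\big).
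$$
Parametrize the segment from $\gamma(s)$ to $\zeta(s)$ by $[0,1]$, and let $Y$ be the normal part of the Jacobi field of this variation. If $K\leq-\kappa<0$ along the segment, the second variation formula gives
$$
D''(s)\geq 2\int_0^1\big(|Y'|^2+\kappa D(s)|Y|^2\big)\geq\min\{1,\kappa D(s)\}\,|Y(0)|^2 .
$$
As $h\to0$ these segments converge to the segment from $x$ to $y(x)$. Therefore the lower second symmetric derivative of $u\circ\gamma$ at $0$ is at least $c\big(1-\langle v,\nabla u\rangle^2/|\nabla u|^2\big)$, with $c>0$ locally uniform in $U$.

It follows that, for $\varepsilon>0$, the lower second symmetric derivatives of $u_\varepsilon=(e^{\varepsilon u}-1)/\varepsilon$ along unit speed geodesics have locally uniform positive lower bounds in $U$. So $u_\varepsilon$ is strongly convex on $U$: near each point it is the sum of a convex function and a smooth function with positive definite Hessian. The theorem of Greene and Wu \cite{GW76,GW79} states that such a function, on any Riemannian manifold, is a uniform limit of $C^\infty$ convex functions. Take one of them, $g_0$, with $|g_0-u_\varepsilon|\leq\varepsilon$ on $U$.

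If $U=M$ put $g=g_0$. Otherwise let $m=\min u_\varepsilon$. The function $g=\mu_\varepsilon(g_0,m+3\varepsilon)$ equals $m+3\varepsilon$ near $\partial U$, and we extend it by this constant. In both cases $g$ is smooth and convex on $M$, and $|g-u_\varepsilon|\leq4\varepsilon$. Finally, $u_\varepsilon\to u$ on compact sets as $\varepsilon\to0$.
\end{proof}

\section{A key lemma in the plane}

Let $\eta(s)=\exp(-1/s)$ for $s>0$ and $\eta(s)=0$ for $s\leq 0$, and let $\psi(s)=\int_0^s\eta$. The function $\psi$ is smooth and convex, it vanishes exactly on $(-\infty,0]$, we have $0\leq\psi'\leq1$, and $\psi''$ is bounded.

We denote the points of $\R^2$ by $b=(t,y)$. Given a continuous function $c:[0,\frac12]\to[0,\infty)$, define
\begin{equation}\label{defw}
\ell_\alpha(t,y)=\sqrt{1-\alpha^2}\,y-\alpha\big(t+c(\alpha)\big),\qquad
w=\int_0^{1/2}\eta(\alpha)\,\psi(\ell_\alpha)\,d\alpha .
\end{equation}
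Then $w$ is smooth, convex, nonnegative and $1$-Lipschitz, with bounded Hessian, and it vanishes on the quadrant $\{t\geq0,\ y\leq0\}$. Just above this quadrant $\nabla w$ is extremely small, but its direction differs from the vertical by an angle at least of order $y$.

\begin{lemma}\label{tilt}
Let $t>0$, $0<y<1$, and $T=1+t+\max c$. At the point $(t,y)$ we have
$$
|\nabla w|\leq\eta(y),\qquad w_y>0,\qquad -w_t\geq\frac{y}{16T}\,w_y .
$$
\end{lemma}
\begin{proof}
Put $m(\alpha)=\eta(\alpha)\eta(\ell_\alpha(t,y))$, so that
$$
w_y=\int_0^{1/2}\sqrt{1-\alpha^2}\,m(\alpha)\,d\alpha,\qquad -w_t=\int_0^{1/2}\alpha\, m(\alpha)\,d\alpha .
$$
The first inequality holds because $\ell_\alpha\leq y$. If $y/4T\leq\alpha\leq y/2T$, then $\ell_\alpha\geq(\sqrt3-1)y/2\geq y/3$, and so $m(\alpha)\geq\exp(-7T/y)$. In particular $w_y>0$. If $\alpha\leq y/8T$, then $m(\alpha)\leq\exp(-8T/y)$. Thus at least half of the integral of $m$ comes from $\alpha\geq y/8T$, which gives the last inequality.
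\end{proof}

\begin{lemma}\label{key}
Let $u$ be of class $C^2$ near $(t_0,0)$, where $t_0>0$, and suppose that $u_y=0$ for $y\leq0$. Assume that for all small $y>0$ there are points $p,q$, at distance $o(y)$ from $(t_0,y)$, such that
$$
\langle\nabla u(p),\nabla w(q)\rangle\geq0 .
$$
Then $u_t(t_0,0)\leq0$.
\end{lemma}
\begin{proof}
The function $u_y$ vanishes on a half-plane, so its differential at $(t_0,0)$ is zero. Hence $u_y(p)=o(y)$. Dividing the hypothesis by $w_y(q)>0$ we get
$$
u_t(p)\,\frac{-w_t(q)}{w_y(q)}\leq u_y(p)=o(y).
$$
By Lemma \ref{tilt}, the quotient on the left is at least a fixed positive multiple of $y$. This is impossible if $u_t(t_0,0)>0$.
\end{proof}

\section{Flat cylinders of variable height}

Take a closed orientable hyperbolic surface $\Sigma$ of genus six, and five disjoint simple closed geodesics whose union does not disconnect it. They have disjoint collars on which the metric is $dr^2+\cosh^2r\,ds^2$. In each collar replace $\cosh r$ with $\mu_\delta(\cosh r,1+2\delta)$, for a small $\delta>0$. This function is convex, it is constant near $r=0$, and it equals $\cosh r$ outside a small interval. The new metric on $\Sigma$ has $K\leq0$ and contains five disjoint flat cylinders $A_1,\dots,A_5$. After rescaling $s$, their metrics are $dr^2+ds^2$, with $|r|\leq r_0$. The closure $\Sigma_0$ of their complement is a compact connected surface of genus one with geodesic boundary.

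Fix a smooth function $\chi:\R\to[0,1]$, not identically zero, with support in $(-r_0,r_0)$ and $\int\chi\leq\frac12$. Let $w$ be the function \eqref{defw} with $c=0$, and put
\begin{gather*}
w_1=\psi(|y|),\qquad w_2=\psi(|y+1|),\qquad w_3=\psi(|t+y|/2),\\
w_4=w(t,y),\qquad w_5=w(1-t,y).
\end{gather*}
All five functions are smooth, convex, nonnegative and $1$-Lipschitz on $\R^2$, with bounded Hessians. We give $M=\Sigma\times\R^2$ the product metric over $\Sigma_0$, and over $A_i$ the metric
\begin{equation}\label{metric}
|db|^2+ds^2+J^2dr^2,\qquad J=1+\chi(r)\,w_i(b).
\end{equation}
The planes $\{x\}\times\R^2$ are totally geodesic and flat. Finally, let $Q=[0,1]\times[-1,0]$ and
$$
f(x,b)=\dist(b,Q).
$$

\begin{lemma}\label{geometry}
The manifold $M$ is complete, its curvature is nonpositive and bounded, and its injectivity radius is positive. The function $f$ is a $1$-Lipschitz convex exhaustion.
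\end{lemma}
\begin{proof}
The metric dominates the product metric, so it is complete and $f$ is $1$-Lipschitz. Clearly $f$ is an exhaustion.

Over $A_i$ the hypersurfaces $\{r=\text{const}\}$ are totally geodesic and flat. Let $N=J^{-1}\partial_r$ be their unit normal. By the Gauss and Codazzi equations, the curvature tensor is determined by the components $\langle R(X,N)N,Y\rangle$ with $X,Y\perp N$. From $\nabla_XN=0$ and $\nabla_NN=-\nabla_bJ/J$ we see that these components are $-\chi D^2w_i(X,Y)/J$. Every tangent $2$-plane has an orthonormal basis $X+aN$, $Y$ with $X,Y\perp N$, and its curvature is then
$$
-a^2\chi\, D^2w_i(Y,Y)/J .
$$
This quantity is nonpositive and bounded, as is the curvature over $\Sigma_0$.

Since $K\leq0$, there are no conjugate points and nonconstant geodesic loops are not contractible. The projection onto $\Sigma$ does not increase lengths and is a homotopy equivalence. Hence the lengths of these loops are bounded below, and the injectivity radius is positive.

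It remains to show that $f$ is convex. Let $\pi:\R^2\to Q$ be the nearest point projection. It has the form $\pi(t,y)=(k(t),-k(-y))$, where $k$ is the nearest point projection of $\R$ onto $[0,1]$. So $\pi$ does not increase $|y|$, $|y+1|$ or $|t+y|$. Moreover $w_4$ and $w_5$ vanish on $Q$. Thus $w_i\circ\pi\leq w_i$ for all $i$, and by convexity
\begin{equation}\label{admissible}
\langle b-\pi(b),\nabla w_i(b)\rangle\geq0 .
\end{equation}
Let $\beta(\sigma)$ be the $\R^2$-component of a geodesic of $M$. Over $\Sigma_0$ we have $\beta''=0$, while over $A_i$ the geodesic equations give
\begin{equation}\label{geodesic}
\beta''=a\,\nabla w_i(\beta),\qquad a=J\chi(r)\,(r')^2\geq0 .
\end{equation}
Fix $\sigma_0$ and put $b=\beta(\sigma_0)$. Let $\xi$ be the unit vector in the direction of $b-\pi(b)$ if $b\notin Q$, and $\xi=0$ if $b\in Q$. Then
$$
\dist(\beta(\sigma),Q)\geq\dist(b,Q)+\langle\xi,\beta(\sigma)-b\rangle ,
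$$
with equality at $\sigma_0$. By \eqref{admissible} and \eqref{geodesic}, the right side has a nonnegative second derivative at $\sigma_0$. Schwarz's criterion shows that $\dist(\beta(\cdot),Q)$ is convex.
\end{proof}

We now pass to the universal cover $\widetilde M=\widetilde\Sigma\times\R^2$. The components of the preimage of $A_i$ in $\widetilde\Sigma$ will be called \emph{strips of type $i$}, and those of the preimage of $\Sigma_0$ will be called \emph{plates}. Plates are closed convex sets bounded by complete geodesics. Each strip lies between two plates, and each plate is adjacent to strips of all five types.

A \emph{crossing} of a strip is a geodesic segment $\tau$ of $\widetilde\Sigma$ which traverses the strip orthogonally and has its endpoints in the two adjacent plates. If the strip has type $i$ and we extend $r$ as arc length along $\tau$, then $\tau\times\R^2$ is totally geodesic in $\widetilde M$, with metric $|db|^2+J^2dr^2$.

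\begin{lemma}\label{crossing}
Let $\tau$ be a crossing of a strip of type $i$, and let $(r(\sigma),\beta(\sigma))$ be a unit speed geodesic of $\tau\times\R^2$ with $\beta(0)=b$ and $\beta'(0)=0$. Then $r$ is monotone and reaches an endpoint of $\tau$ at a finite time $\sigma_1$. Moreover
$$
|\beta(\sigma)-b|\leq C|\nabla w_i(b)|\qquad\text{for }0\leq\sigma\leq\sigma_1,
$$
where $C$ depends only on $\tau$ and on an upper bound for $|b|$.
\end{lemma}
\begin{proof}
Say $r'(0)>0$. As long as $|\beta'|<1$ we have $Jr'=\sqrt{1-|\beta'|^2}>0$, and \eqref{geodesic} gives $|\beta''|\leq\chi(r)r'$. Hence $|\beta'|\leq\int\chi\leq\frac12$ throughout. Consequently $Jr'\geq\sqrt3/2$ and $J\leq1+w_i(b)+\sigma/2$. The lower bound for $r'$ so obtained has a divergent integral. Therefore $\sigma_1$ is finite, and bounded in terms of $\tau$ and $|b|$.

Since $a\leq1$ in \eqref{geodesic}, we have $|\beta''|\leq|\nabla w_i(b)|+\|D^2w_i\|_\infty|\beta-b|$. Gronwall's inequality concludes the proof.
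\end{proof}

\section{Proof of Theorem \ref{main}}

Statements (2) and (3) of the theorem will both come from the following result.

\begin{proposition}\label{rigidity}
Let $\varphi$ be a $C^2$ convex function on $\widetilde M$ which is bounded above on $\widetilde\Sigma\times\{b\}$ for each $b\in\R^2$. Then $\varphi$ is constant.
\end{proposition}
\begin{proof}
\noindent{\bf I.} Let $P$ be a plate. The metric on $P\times\R^2$ is a product, so each $\varphi(\cdot,b)$ is convex on $P$. Let $N_P$ be the set of interior points of $P$ at which all these functions attain their minimum over $P$. This set is convex, and at its points the differential of $\varphi(\cdot,b)$ vanishes for every $b$.

Since $\Sigma_0$ has genus one and geodesic boundary, it contains two closed geodesics with intersection number one. They cross transversally at an interior point $z$. Their lifts to $P$ are complete geodesics, along which $\varphi(\cdot,b)$ is convex and bounded above, hence constant. So every lift of $z$ to $P$ is a critical point of each $\varphi(\cdot,b)$, and therefore belongs to $N_P$.

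Let $\Lambda$ be a boundary line of $P$. Some deck transformation translates $\Lambda$ and preserves $P$. Hence the orthogonal projection of $N_P$ to $\Lambda$ is unbounded in both directions. Being connected, it is all of $\Lambda$. We conclude that
\begin{equation}\label{ends}
\parbox{0.8\textwidth}{\emph{every point of a strip lying between plates $P'$ and $P$ belongs to a crossing with one endpoint in $N_{P'}$ and the other in $N_P$.}}
\end{equation}
For $x\in N_P$ the function $u_P=\varphi(x,\cdot)$ does not depend on $x$. It is convex and of class $C^2$ on $\R^2$.

\medskip
\noindent{\bf II.} Fix $P$ and write $u=u_P$. We claim that, for every $i$ and every $b$ in a given bounded set, there are points $p,q\in\R^2$ with
\begin{equation}\label{constraint}
|p-b|,\ |q-b|\leq C|\nabla w_i(b)|,\qquad\langle\nabla u(p),\nabla w_i(q)\rangle\geq0 ,
\end{equation}
where $C$ does not depend on $b$.

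Choose a strip of type $i$ adjacent to $P$, and a crossing $\tau$ from $x'\in N_{P'}$ to $x\in N_P$. Let $\gamma$ be the geodesic of Lemma \ref{crossing} which starts at $(x',b)$ and points into $\tau$. It ends at $(x,p)$, where $p=\beta(\sigma_1)$. Since $x'\in N_{P'}$ and $\beta'(0)=0$, we have $(\varphi\circ\gamma)'(0)=0$. By convexity, and because $x\in N_P$,
$$
0\leq(\varphi\circ\gamma)'(\sigma_1)=\langle\nabla u(p),\beta'(\sigma_1)\rangle=\int_0^{\sigma_1}a(\sigma)\,\langle\nabla u(p),\nabla w_i(\beta(\sigma))\rangle\,d\sigma .
$$
Here $a\geq0$, and $a$ does not vanish identically since $\gamma$ traverses the strip. So the scalar product in the integrand is nonnegative for some $\sigma$. With $q=\beta(\sigma)$, the claim follows from Lemma \ref{crossing}.

\medskip
\noindent{\bf III.} We show that $u$ is constant. For $i=1,2,3$ the function $w_i$ vanishes on a line. Let $b_0$ be a point of this line and $\nu$ a unit normal. Apply \eqref{constraint} to $b=b_0\pm h\nu$, with $h>0$ small. As $|\nabla w_i(b)|=o(h)$, the point $q$ lies on the same side of the line as $b$, and $\nabla w_i(q)$ is a positive multiple of $\pm\nu$. Letting $h\to0$ we get $\langle\nabla u(b_0),\nu\rangle=0$. Thus $u_y=0$ on the lines $y=0$ and $y=-1$, and
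\begin{equation}\label{diagonal}
u_t+u_y=0\quad\text{on the line }t+y=0 .
\end{equation}
By convexity, $u_y=0$ on the whole band $-1\leq y\leq0$.

Now take $i=4$ and $b=(t_0,y)$, with $t_0>0$ and $y>0$ small. By Lemma \ref{tilt}, $|\nabla w_4(b)|=o(y)$. Hence \eqref{constraint} is the hypothesis of Lemma \ref{key}, and we obtain
$$
u_t(t,0)\leq0\quad\text{for }t>0 .
$$
The same argument with $i=5$, applied to $u(1-t,y)$, gives $u_t(t,0)\geq0$ for $t<1$. But $u_t(\cdot,0)$ is nondecreasing, so it vanishes identically.

A convex function on $\R^2$ which is constant on a line is constant on every parallel line. Thus $u_t=0$ everywhere, and $u$ depends only on $y$. By \eqref{diagonal}, $u$ is constant.

\medskip
\noindent{\bf IV.} For every plate $P$, the points of $N_P\times\R^2$ are now known to be critical points of $\varphi$. So $\varphi$ has a minimum $m$ on $\widetilde M$, attained on all these sets.

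Let $x$ be a point of a strip, let $b\in\R^2$, and take a crossing $\tau$ through $x$ as in \eqref{ends}. By Lemma \ref{crossing}, the geodesic of $\tau\times\R^2$ through $(x,b)$ with $\beta'=0$ at that point reaches both $N_{P'}\times\R^2$ and $N_P\times\R^2$. Convexity gives $\varphi(x,b)=m$.

Finally let $x$ be a point of a plate $P$, and consider a geodesic ray of $\widetilde\Sigma$ which starts in $N_P$ and passes through $x$. If it stays in $P$, then $\varphi(\cdot,b)$ is convex and bounded above along it, hence nonincreasing. If it does not, it meets $\partial P$ at or after $x$, at a point where $\varphi(\cdot,b)=m$. In either case $\varphi(x,b)\leq m$. Hence $\varphi\equiv m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=4$, and take $M$ and $f$ as in Section 4. Multiplying the metric by a constant, we may assume $-1\leq K\leq0$. Statement (1) follows from Lemmas \ref{geometry} and \ref{moreau}. The lift of a continuous function on $M$ is bounded on each $\widetilde\Sigma\times\{b\}$, and so is any function at bounded distance from the lift of $f$. As $f$ is unbounded, Proposition \ref{rigidity} yields (2) and (3).

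For $n>4$ take the product of $M$ with a flat torus of dimension $n-4$, and pull back $f$. The convex functions on $\widetilde M\times\R^{n-4}$ which arise in (2) and (3) are bounded along the second factor. Hence they do not depend on it, and the same proof applies.
\end{proof}

\begin{remark}\label{local}
Let $n=4$ and $R>0$, and let $\varphi$ be of class $C^2$ and convex only on the relatively compact set $\{f<R\}\subset M$. Step III uses \eqref{constraint} only at points $b$ close to the zero set of $w_i$, and the corresponding geodesics have $\beta$ close to $b$. So the argument still shows that $u(t,0)$ is constant for $-R<t<1+R$. The function $f$ is not constant along this segment. Therefore $f$ cannot be approximated on $\{f\leq R/2\}$ even by such functions $\varphi$.
\end{remark}

\section{Dimension three}

Take a hyperbolic torus with one geodesic boundary component, and flatten its collar as in Section 4. Continue the flat part to a half-infinite cylinder. We obtain a complete surface $\widehat F$ with $K\leq0$, whose end has coordinates $y>-\delta$ and $s$, with $s$ periodic, and the metric
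$$
dy^2+\rho(y)^2ds^2 .
$$
After translating $y$, rescaling $s$ and decreasing $\delta$, we have $\rho=1$ for $y\geq0$ and $\rho'<0$ for $-\delta<y<0$. Let $F$ be the compact surface obtained by removing $\{y>0\}$ from $\widehat F$.

Put $H(t)=1+\psi(-t)$. This function is convex, it equals $1$ for $t\geq0$, it grows linearly as $t\to-\infty$, and $H'$ and $H''$ are bounded. The plane $B=(\R^2,\,dt^2+H^2dy^2)$ is a Cartan--Hadamard surface of bounded curvature $-H''/H$. The function $H$ is convex on $B$, with bounded Hessian $H''dt^2+H(H')^2dy^2$.

\begin{lemma}\label{G}
There is a smooth convex function $G\geq0$ on $B$, with bounded Hessian, which vanishes for $y\leq0$ and which coincides for $t>0$ with a function $w$ of the form \eqref{defw}.
\end{lemma}
\begin{proof}
By Clairaut's relation, for $0\leq\alpha\leq\frac12$ the graph of
$$
y_\alpha(t)=\int_{-\infty}^t\frac{\alpha\,dt'}{H(t')\sqrt{H(t')^2-\alpha^2}}
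$$
is a complete geodesic of $B$. The integral converges because $H$ grows linearly, and $y_\alpha\geq0$. Let $d_\alpha$ be the signed distance to this geodesic, positive above it. It depends smoothly on $\alpha$ and on the point, and its Hessian is bounded in terms of the curvature of $B$. Its positive part is the distance to a convex half-plane, so it is convex. Therefore
$$
G=\int_0^{1/2}\eta(\alpha)\,\psi(d_\alpha)\,d\alpha
$$
is smooth and convex, has bounded Hessian, and vanishes for $y\leq0$.

The region $t>0$ is Euclidean. There the geodesic is the line $\ell_\alpha=0$, with
$$
c(\alpha)=\sqrt{1-\alpha^2}\int_{-\infty}^0\frac{dt'}{H(t')\sqrt{H(t')^2-\alpha^2}} .
$$
If $t>0$ and $\ell_\alpha(t,y)>0$, the foot of the perpendicular from $(t,y)$ to this line has first coordinate $t+\alpha\ell_\alpha>0$, and so $d_\alpha=\ell_\alpha$. If $t>0$ and $\ell_\alpha\leq0$, then $d_\alpha\leq0$. Hence $G=w$ for $t>0$.
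\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
On $M=\R\times\widehat F$ consider the metric which is $dt^2+H(t)^2g_{\widehat F}$ over $F$, and
$$
dt^2+H^2dy^2+(H\rho+G)^2ds^2
$$
over the end $y>-\delta$. The two definitions agree where both apply, since $G=0$ for $y\leq0$. We use the warped product formulas of \cite{BO}. Over $F$ the eigenvalues of the curvature operator are $-H''/H$ and $(K_{\widehat F}-(H')^2)/H^2$. For $y\geq0$ they are $-H''/H$ and the eigenvalues of $-\Hess(H+G)/(H+G)$ on $B$. All of them are nonpositive and bounded.

The metric dominates $dt^2+g_{\widehat F}$, so it is complete. Collapsing the end of $\widehat F$ onto $\partial F$ and sending $t$ to $0$, we obtain a $1$-Lipschitz retraction of $M$ onto $C=\{0\}\times F$, homotopic to the identity. As in Lemma \ref{geometry}, this shows that the injectivity radius is positive. The retraction lifts to a $1$-Lipschitz retraction of $\widetilde M$ onto the preimage of $C$. Since shortest paths in $\widetilde M$ are unique, this preimage is convex. Hence $f=\dist(\cdot,C)$ is a convex exhaustion of $M$. Note that $f=t$ on $[0,\infty)\times F$.

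Let $\varphi$ be a $C^2$ convex function on $M$. For $t>0$ and $y>-\delta$ the metric is $dt^2+dy^2+W^2ds^2$, with $W=\rho+w$. Thus
$$
0\leq\Hess\varphi(\partial_s,\partial_s)=\varphi_{ss}+W\,(W_t\varphi_t+W_y\varphi_y).
$$
Let $u(t,y)$ be the mean of $\varphi$ with respect to $s$. This is a $C^2$ function, and integration in $s$ gives
\begin{equation}\label{mean}
\langle\nabla u,\nabla W\rangle\geq0 .
\end{equation}
For $y<0$ this says that $\rho'u_y\geq0$. Hence $u_y(t,0)\leq0$.

For $t>0$ the surface $\{t\}\times F$ is totally geodesic, so $\varphi(t,\cdot)$ is convex on $F$. The integral of its Laplacian over $F$ is the length of $\partial F$ times $u_y(t,0)$, which is nonpositive. So its Hessian vanishes and its gradient is parallel. As $F$ is not flat, $\varphi(t,\cdot)$ is constant on $F$. In particular $u_y=0$ for $y\leq0$.

For $y>0$, inequality \eqref{mean} reads $\langle\nabla u,\nabla w\rangle\geq0$. Lemma \ref{key}, with $p=q=(t_0,y)$, gives $u_t(t_0,0)\leq0$ for all $t_0>0$. We have proved that on $(0,\infty)\times F$ every $C^2$ convex function is a nonincreasing function of $t$. Such a function is not an exhaustion, and $f$ is not a pointwise limit of such functions. A rescaling of the metric gives $-1\leq K\leq0$.
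\end{proof}

\begin{proof}[Proof of Corollary \ref{sets}]
The sublevel sets of $f$ provide the exhaustion. Suppose that $D$ is a compact totally convex domain with $C^2$ boundary. Its preimage $\widetilde D$ in $\widetilde M$ is convex, so $\dist(\cdot,D)$ is convex. Since $K\leq0$, the outward normal exponential map of $\partial\widetilde D$ is a $C^1$ diffeomorphism onto the exterior of $\widetilde D$. Hence the gradient of the distance is of class $C^1$ on the exterior, up to the boundary. As $\psi$ vanishes to infinite order at $0$, the function $\psi(\dist(\cdot,D))$ is a convex exhaustion of class $C^2$. This contradicts Theorem \ref{main} or Theorem \ref{three}.
\end{proof}

\section{A counterexample in the Hilbert space}

The coordinate cone of $\ell_2$ was used by Wells \cite{Wells} and by Nemirovski\u{\i} and Semenov \cite{NS} to rule out approximations with \emph{uniformly} controlled second derivatives. We will see that for convex functions no uniformity is needed.

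\begin{proof}[Proof of Theorem \ref{hilbert}]
Suppose that $g\in C^2(\ell_2)$ is convex and $\big|g(x)-\|x^+\|\big|\leq C$ for all $x$. Let $(e_i)$ be the standard basis. For every $x$ and $i$, the convex function $s\mapsto g(x-se_i)$ is bounded above on $[0,\infty)$. Hence
\begin{equation}\label{monotone}
g(x-se_i)\leq g(x)\qquad\text{for }s\geq0 .
\end{equation}

Fix $\alpha>0$ and $x\in\ell_2$. By Taylor's formula,
$$
g(x+h)-g(x-h)=2\langle\nabla g(x),h\rangle+o(\|h\|^2).
$$
If $s>0$ is small enough, the remainder is at most $\alpha s^2/2$ for all $h$ of norm $s$. Given such an $s$, we can choose $i$ with $2s\langle\nabla g(x),e_i\rangle\leq\alpha s^2/2$, because $\langle\nabla g(x),e_i\rangle\to0$. Together with \eqref{monotone}, this gives
\begin{equation}\label{step}
g(x+se_i)\leq g(x)+\alpha s^2 .
\end{equation}

Let $R>0$, and order coordinatewise the closed set
$$
Z=\{x\in\ell_2:\ x\geq0,\ \|x\|\leq R,\ g(x)\leq g(0)+\alpha\|x\|^2\},
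$$
which contains $0$. If $0\leq x\leq x'$, then $\|x'-x\|^2\leq\|x'\|^2-\|x\|^2$. So every chain in $Z$ is a Cauchy net, and its limit is an upper bound in $Z$. By Zorn's lemma, $Z$ has a maximal element $x$. If $\|x\|<R$, then \eqref{step} and the inequality $\|x+se_i\|^2\geq\|x\|^2+s^2$ show that $x+se_i\in Z$ for some $s>0$ and some $i$, which is impossible. Hence $\|x^+\|=\|x\|=R$, and
$$
R-C\leq g(x)\leq g(0)+\alpha R^2\leq C+\alpha R^2 .
$$
Taking $R>2C+1$ and $\alpha=R^{-2}$ we reach a contradiction.
\end{proof}

Composing $\|x^+\|$ with the orthogonal projection onto a copy of $\ell_2$, we obtain a counterexample on every infinite-dimensional Hilbert space.

\end{document}
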